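# The common fragment of LTL and CTL is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the LTL formulas that have an equivalent CTL formula, and prove that recognizing them is EXPSPACE-complete. Decidability of this problem has been open since the 1980s. We also obtain a decidable characterization for CTL with fairness (ECTL⁺), and show that the LTL formulas expressible in CTL are closed under disjunction.

## 1. Introduction

Weber [16] classified the complexity of satisfiability for extensions of CTL by Boolean path formulas, fairness and past. He closed by pointing to the open questions about their expressive power. One of the oldest questions of this kind goes back to Emerson and Halpern [6] and to Clarke and Draghicescu [4]:

> Given an LTL formula $\varphi$, can one decide whether $\mathsf A\varphi$ ("all paths satisfy $\varphi$") is expressible in CTL?

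### Previous results

- Clarke and Draghicescu [4] solved the converse problem: one can decide whether a CTL\* formula is expressible in LTL.
- Kupferman and Vardi [8] showed that $\mathsf A\varphi$ is expressible in the alternation-free $\mu$-calculus iff $\varphi$ is recognized by a deterministic Büchi automaton. This is necessary but not sufficient for expressibility in CTL.
- Maidl [10] characterized the common fragment of LTL and the universal fragment ACTL. Bojańczyk [2] proved it decidable, and showed that it is strictly smaller than the common fragment of LTL and CTL.
- Boker and Shaulian [3] gave necessary conditions and sufficient conditions for expressibility in CTL, which do not match.
- In 2026, Benerecetti, Della Monica, Matteo, Mogavero and Puppis [1] solved the problem for CTL *with past*, with an EXPSPACE upper bound and a PSPACE lower bound. They state the problem for CTL as open.

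### New results

**Theorem A.** *Deciding whether $\mathsf A\varphi$ is equivalent to a CTL formula, for a given LTL formula $\varphi$, is EXPSPACE-complete. Hardness holds already for safety properties. If an equivalent CTL formula exists, it can be computed.*

The algorithm rests on a characterization that mentions only words.

Fix $\Sigma=2^{AP}$ with $AP$ finite. A *graph* is a finite Kripke structure: a finite directed graph in which each vertex $v$ has a label $\lambda(v)\in\Sigma$ and at least one successor. The label of a finite walk $v_0\dots v_n$ is $\lambda(v_0)\cdots\lambda(v_{n-1})$. The last vertex is omitted so that labels concatenate. We use the same symbol for a walk and its label.

For $L\subseteq\Sigma^\omega$, write $v\models\mathsf AL$ if every infinite walk from $v$ has its label in $L$. By the finite model property of CTL\* [7], equivalence of formulas over graphs is the same as equivalence over all Kripke structures or all computation trees.

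A *circuit* $(G,g,e)$ consists of a graph $G$, a vertex $g$, and a nonempty closed walk $e$ at $g$ that visits every vertex of $G$. The walk need not use every edge. A *loop* is any closed walk at $g$, possibly empty. We write $\Lambda$ for the set of loops.

**Theorem B.** *Let $L\subseteq\Sigma^\omega$ be LTL-definable. Then $\mathsf AL$ is CTL-definable iff the following hold for every circuit $(G,g,e)$, every nonempty loop $z$, and all $u\in\Sigma^*$, $x\in\Sigma^\omega$.*

- **(F)** *If $u\Lambda z e^n x\subseteq L$ for all large $n$, then $ue^nx\in L$ for all large $n$.*
- **(I)** *If $u\Lambda z^\omega\subseteq L$, then $ue^\omega\in L$.*

For example, let $G$ have vertices labelled $a$ and $b$, with edges $a\to b$, $b\to a$ and $a\to a$. Take $e=ab$ and $z=a$. Then "some factor $aa$ occurs" violates (I), which recovers the classical example of [6]. The property "no prefix lies in $(ab)^*c$" violates (F).

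Section 3 proves necessity in Theorem B. Sections 4 and 5 prove sufficiency; the main step is Lemma 4. Sections 6 and 7 prove Theorem A, and Section 8 gives further consequences.

## 2. Tools

### 2.1 Words

Let $L$ be defined by an LTL formula $\varphi$ built with $\neg,\wedge,\mathsf X,\mathsf U$. Let $\mathrm{Val}$ be the set of maps from the subformulas of $\varphi$ to $\{0,1\}$. Let $\mathrm{tp}(x)\in\mathrm{Val}$ record the subformulas true of $x\in\Sigma^\omega$.

A letter $a$ acts on $t\in\mathrm{Val}$ as follows. Propositions are read from $a$, Boolean connectives are evaluated as usual, and
$$(a\cdot t)(\mathsf X\alpha)=t(\alpha),\qquad (a\cdot t)(\alpha\mathsf U\beta)=(a\cdot t)(\beta)\vee\big((a\cdot t)(\alpha)\wedge t(\alpha\mathsf U\beta)\big).$$
This extends to finite words, and $\mathrm{tp}(wx)=w\cdot\mathrm{tp}(x)$.

Let $h(w)$ be the function sending $t$ to the pair
$$\big(w\cdot t,\ \{\psi:(w'\cdot t)(\psi)=1\text{ for some nonempty suffix }w'\text{ of }w\}\big).$$
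One can compute $h(ww')$ from $h(w)$ and $h(w')$. So $h$ is a morphism onto a finite monoid $M$, whose elements take $2^{O(|\varphi|)}$ bits to write down. We use two standard facts.

**(M1)** $M$ is aperiodic: for each $s\in M$, the sequence $s^n$ is eventually constant.

**(M2)** For nonempty $w$, $\mathrm{tp}(w^\omega)$ is the unique $t$ such that $w\cdot t=t$ and, whenever $t(\alpha\mathsf U\beta)=1$, the second component of $h(w)(t)$ contains $\beta$.

Both follow by induction on subformulas. Once the values of the proper subformulas of $\psi$ are fixed, prefixing $w$ updates the value of $\psi$ by a constant map or by the identity. The identity occurs only when $\psi=\alpha\mathsf U\beta$ and $\alpha\wedge\neg\beta$ holds throughout $w$. If this happens on $w^\omega$, then $\psi$ is false there.

For $q\subseteq\Sigma^\omega$, put $q\cdot w=\{x:wx\in q\}$. Let $Q=\{L\cdot u:u\in\Sigma^*\}$ be the set of *residuals* of $L$. It is finite, and for $q\in Q$ the residual $q\cdot w$ depends only on $h(w)$.

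In a circuit we may replace $e$ by a power whose image under $h$ is idempotent. By (M1), condition (F) is therefore equivalent to the following statement, for all circuits with $h(e)$ idempotent, all loops $z$ and all $q\in Q$:
$$\bigcap_{w\in\Lambda}q\cdot wze\ \subseteq\ q\cdot e. \tag{F$'$}$$
Condition (I) says that $\Lambda z^\omega\subseteq q$ implies $e^\omega\in q$.

We often use that a nonempty $\omega$-regular language contains an ultimately periodic word.

### 2.2 CTL types

CTL formulas are built from propositions with Boolean connectives, $\mathsf{EX}$, $\mathsf{EU}$ and $\mathsf{EG}$. *Depth* is the nesting depth of temporal operators.

For vertices of arbitrary graphs, write $v\equiv_k v'$ if they satisfy the same formulas of depth at most $k$. The classes are called *$k$-types*. There are finitely many, and each is defined by a formula of depth at most $k$.

The *type graph* $T_k$ has the $k$-types as vertices, with their evident labels. It has an edge $\tau\to\tau'$ if some vertex of type $\tau$ has a successor of type $\tau'$.

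**Lemma 1.**

(a) *If two vertices have the same label and their successors have the same set of $k$-types, then they have the same $k$-type.*

(b) *Every finite walk in $T_k$ is the sequence of $k$-types of a walk in some graph.*

*Proof.* Part (a) follows by induction on formulas, using
$$\mathsf E(\alpha\mathsf U\beta)\equiv\beta\vee(\alpha\wedge\mathsf{EX}\,\mathsf E(\alpha\mathsf U\beta)),\qquad \mathsf{EG}\alpha\equiv\alpha\wedge\mathsf{EX}\,\mathsf{EG}\alpha .$$

For (b), use induction on the length of the walk $\tau_0\tau_1\dots\tau_n$. Realize $\tau_1\dots\tau_n$ by a walk starting at a vertex $v_1$. Take a vertex $v$ of type $\tau_0$ that has a successor of type $\tau_1$. Add a fresh vertex with the label of $v$, and with edges to $v_1$ and to all successors of $v$. By (a), it has type $\tau_0$. ∎

## 3. The conditions are necessary

The construction generalizes the layered models of Emerson and Halpern [6].

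**Proposition 2.** *If (F) or (I) fails, then $\mathsf AL$ is not CTL-definable.*

*Proof.* Take a violation and put $q=L\cdot u$. There are two cases.

- *Case F.* We may assume that $h(e)$ is idempotent and $x$ is ultimately periodic. With $\zeta=zex$, we have $\Lambda\zeta\subseteq q$ and $ex\notin q$.
- *Case I.* With $\zeta=z^\omega$, we have $\Lambda\zeta\subseteq q$ and $e^\omega\notin q$.

Fix $k$. Let $\nu$ be the number of vertices of $G$, and put $d_j=1+j\nu$. We build a graph with layers $0,\dots,d_k$. Each vertex in a positive layer lies *over* a vertex of $G$ and carries its label.

1. Each layer $d$ has an *entry* $[v,d]$ over each vertex $v$ of $G$.
2. From $[v,0]$ there is exactly one infinite walk. It runs through new vertices of layer $0$ and has label $w_v\zeta$, where $w_v$ is a walk from $v$ to $g$.
3. Each vertex over $v$ in a layer $d\ge1$ has an edge to $[v',d']$ whenever $v\to v'$ in $G$ and $d'<d$. These edges are called *jumps*.
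4. *In Case F,* each layer $d\geq 1$ contains a simple path, called its *track*, lying over the walk $ze$ without its last vertex. The track starts at $[g,d]$ and its other vertices are new. Let $b_d$ be the vertex where its $e$-part begins. The last vertex of the track has an edge to $b_{d-1}$. Here $b_0$ starts a unique infinite walk, labelled $x$, through new vertices of layer $0$.
5. *In Case I,* each layer $d\ge1$ contains a simple cycle over $z$, called its *track*. It starts at $[g,d]$ and its other vertices are new. The top layer also contains an entirely new simple cycle over $e$, with first vertex $b_{d_k}$.

An infinite walk from $[g,d_k]$ makes finitely many jumps. Cut it after the last jump, or at its start if there is none. This shows that its label lies in $\Lambda\zeta$ or, in Case F, in $\Lambda ze^dx$ for some $d\ge1$. Hence $[g,d_k]\models\mathsf Aq$.

On the other hand, $b_{d_k}$ starts a walk labelled $e^{d_k}x$ or $e^\omega$. So $b_{d_k}\not\models\mathsf Aq$.

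**Claim.** *For $j\le k$, two vertices over the same vertex of $G$, both in layers $\ge d_j$, have the same $j$-type.*

The claim gives $[g,d_k]\equiv_k b_{d_k}$. Prefix both vertices by a path labelled $u$. By Lemma 1(a), we obtain two vertices of the same $k$-type that disagree on $\mathsf AL$. Since $k$ was arbitrary, the proposition follows.

The claim is clear for $j=0$. Assume it for $j$, and call a vertex *high* if its layer is at least $d_j$. Let $s,t$ lie over $v$ in layers $\ge d_j+\nu$. We show that a temporal formula whose arguments have depth at most $j$, and which holds at $s$, also holds at $t$.

Any walk of length at most $\nu$ from $v$ in $G$ lifts to a high walk from $t$, by jumping down one layer at each step.

*The operator $\mathsf{EX}$.* A high successor of $s$ is matched by lifting one edge. Any other successor of $s$ is an entry, and is also a successor of $t$.

For the other operators we first prove the following.

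> (∗) Let $s=s_0,\dots,s_n$ be a walk with $s_0,\dots,s_{n-1}$ high. Then there is a walk $t=t_0,\dots,t_m$ with $t_m\equiv_j s_n$, in which each of $t_0,\dots,t_{m-1}$ has the $j$-type of one of $s_0,\dots,s_{n-1}$. If $s_n$ is not high, we can take $t_m=s_n$.

If $s_n$ is high, project the walk to $G$, erase its cycles, and lift the resulting simple path. If $s_n$ is an entry that is not high, do the same for $s_0\dots s_{n-1}$ and then jump to $s_n$.

The only other possibility is $s_n=b_{d_j-1}$ in Case F. The walk began above layer $d_j$, so it has traversed the whole $e$-part of the track in layer $d_j$. Since $e$ visits all of $G$, every high vertex has the $j$-type of one of $s_0,\dots,s_{n-1}$. So we may go from $t$ to $[g,d_j]$ through any high vertices, and then follow the track. This proves (∗).

*The operator $\mathsf{EU}$.* Apply (∗) to a witnessing walk up to its first vertex that is not high, and keep the rest of the walk. If there is no such vertex, apply (∗) to the whole walk.

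*The operator $\mathsf{EG}$.* If the witnessing walk leaves the high layers, argue in the same way. Otherwise we are in Case I, and the walk eventually circles a track or the cycle over $e$. Its projection therefore visits every vertex of $z$ infinitely often. Using only vertices of this projection, choose a walk from $v$ to $g$ of length between $1$ and $\nu$. Lift it from $t$, and then circle the track forever. Every $j$-type on this walk occurs on the witnessing walk. ∎

## 4. Reset loops

We now turn (F) and (I) into a form that is easier to use.

**Lemma 3.** *Assume (F) and (I). Every circuit $(G,g,e)$ with $h(e)$ idempotent has a loop $z$ such that, for all $q\in Q$:*

- **(R1)** *$q\cdot zye\subseteq q\cdot e$ for every loop $y$;*
- **(R2)** *if $q\cdot z$ contains the label of some infinite walk from $g$, then $e^\omega\in q$.*

We call such a $z$ a *reset loop*.

*Proof.* For $s,t\in M$, write $s\preceq t$ if $q\cdot s\subseteq q\cdot t$ for all $q\in Q$. Let $N=h(\Lambda)$.

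Consider the idempotents $\mu\in h(e)Nh(e)$ with $\mu\preceq h(e)$; one of them is $h(e)$. Choose one with $|\mu N\mu|$ minimal. Choose a loop $z\in e\Lambda e$ with $h(z)=\mu$. In particular, $z$ visits every vertex.

**Step 1: $h(zyz)=\mu$ for every loop $y$.**

Suppose this fails for $y=g_0\dots g_n$. Let $y_i$ be the initial segment $g_0\dots g_i$. Let $t_i$ be a final segment of the walk $z$ that starts at $g_i$, with $t_0$ and $t_n$ empty. Put $s_i=h(zy_it_iz)$.

Then $s_0=\mu\ne s_n$, so there is an $i$ with $s_i=\mu\neq s_{i+1}$. Put
$$\alpha=zy_{i+1},\qquad\beta=t_{i+1}z,\qquad s=h(\alpha\beta)=s_{i+1}\in\mu N\mu .$$
As a word, $\alpha=zy_i\lambda(g_i)$ is a prefix of $zy_it_iz$. Also, $\beta$ is a suffix of $zz$. So there are words $\alpha',\beta'$ with $h(\alpha\alpha')=h(\beta'\beta)=\mu$.

Form a new circuit. Take a simple cycle labelled $\alpha\alpha'\beta'\beta$, based at its first position, and add an edge from the last position of $\alpha$ to the first position of $\beta$. The full cycle has image $\mu$. Every loop of this circuit has image $1$, $\mu$ or a power of $s$.

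By (M1), choose $\pi\geq1$ with $s^{\pi+1}=s^\pi$. Then $h(w)s^\pi\mu=s^\pi$ for every loop $w$ of the new circuit. Condition (F′), applied with the loop $(\alpha\beta)^\pi$, gives $s^\pi\preceq\mu\preceq h(e)$.

The idempotent $s^\pi$ lies in $\mu N\mu$. It differs from $\mu$, since otherwise $s=s\mu=s^{\pi+1}=\mu$. Moreover $\mu\notin s^\pi Ns^\pi$, since otherwise $\mu=s^\pi\mu=s^\pi$. Thus $s^\pi Ns^\pi\subsetneq\mu N\mu$, which contradicts minimality.

**Step 2: (R1).**

By Step 1, $(q\cdot z)\cdot wzye=q\cdot zye$ for every loop $w$. Apply (F′) to the residual $q\cdot z$ and the loop $zy$. We get
$$q\cdot zye\subseteq q\cdot ze=q\cdot z\subseteq q\cdot e .$$

**Step 3: (R2).**

This step is in the spirit of Landweber's criterion [9]. We may assume that the given infinite walk has the form $y_0f^\omega$. Here $y_0$ leads from $g$ to a vertex $g'$, and $f$ is a nonempty closed walk at $g'$ with $h(f)$ idempotent. Let $y_1$ lead from $g'$ back to $g$, and put
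$$p=q\cdot zy_0f,\qquad f'=y_1zy_0f .$$
Then $f^\omega\in p$ and $p\cdot f=p$. By Step 1, also $p\cdot f'=p$.

The words $f$ and $f'$ start with the same letter. Form the graph consisting of two simple cycles, labelled $f$ and $f'$, that share only their first vertex. With the walk $ff'$ it is a circuit, and all its loops fix $p$. By (I), $(ff')^\omega\in p$.

Now consider the loop $z'=zy_0ffy_1$ of $G$. We have $z'^{\,\omega}=zy_0f(ff')^\omega$. By Step 1, $(q\cdot z)\cdot wzy_0f=p$ for every loop $w$ of $G$. Hence $\Lambda z'^{\,\omega}\subseteq q\cdot z$, and (I) gives $e^\omega\in q\cdot z$. Therefore $e^\omega\in q\cdot ze\subseteq q\cdot e$, which means $e^\omega\in q$. ∎

## 5. The conditions are sufficient

In this section we assume only that every circuit with $h(e)$ idempotent has a reset loop.

For a vertex $v$ and $k\ge0$, let
$$P_k(v)=\{q\in Q:\ v'\models\mathsf Aq\text{ for some vertex }v'\equiv_kv\text{ of some graph}\}.$$
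For $k<0$, put $P_k(v)=Q$. Thus $P_k(v)$ consists of the residuals that formulas of depth $k$ cannot rule out at $v$. These sets have three basic properties.

**(P1)** $P_{k+1}(v)\subseteq P_k(v)$. The set $P_k(v)$ depends only on the $k$-type of $v$, and it is upward closed in $(Q,\subseteq)$.

**(P2)** If $v\to v'$, then $P_{k+1}(v)\cdot\lambda(v)\subseteq P_k(v')$.

**(P3)** Let $v_0\dots v_n$ be a walk with $n\ge1$, let $k\ge0$, and let $q\in P_{k+2}(v_0)$. Then some graph has a nonempty walk $y$ such that:

- its first and last vertices have the $k$-types of $v_0$ and $v_n$, respectively;
- each inner vertex has the $k$-type of one of $v_1,\dots,v_{n-1}$;
- $q\cdot y\in P_k(v_n)$.

Property (P1) is immediate. For (P2), a witness for $q\in P_{k+1}(v)$ has a successor with the $k$-type of $v'$.

For (P3), let $\alpha$ define the union of the $k$-types of $v_1,\dots,v_{n-1}$, and let $\beta$ define the $k$-type of $v_n$. Then $v_0\models\mathsf{EX}\,\mathsf E(\alpha\mathsf U\beta)$. So a witness for $q\in P_{k+2}(v_0)$ satisfies this formula too, which gives the walk $y$. Its last vertex satisfies $\mathsf A(q\cdot y)$.

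Iterating (P2) loses one unit of depth at each step. The key lemma says that the total loss is bounded, however long the walk is.

**Lemma 4 (bounded loss).** *There is $c_0=2^{O(|Q|^2)}$ such that, for every integer $k$ and every walk $v_0\dots v_n$ with label $w$,*
$$P_k(v_0)\cdot w\subseteq P_{k-c_0}(v_n).$$

*Proof.* By downward induction on $m=|Q|,\dots,0$, we find constants $c_m\geq0$ with the following property.

> $(H_m)$ For every $k$ and every walk $v_0\dots v_n$ with label $w$: if $|P_k(v_i)|\ge m$ for all $i$, then $P_k(v_0)\cdot w\subseteq P_{k-c_m}(v_n)$.

The lemma is $(H_0)$. For $m=|Q|$, take $c_m=0$.

Suppose $(H_{m+1})$ holds with $c=c_{m+1}$. Put
$$B=4^{|Q|}+1,\qquad c_m=B(c+3).$$
This recursion gives the stated bound on $c_0$. Suppose that $k$ and $v_0\dots v_n$ violate $(H_m)$. Then $k-c_m\ge0$.

**Choosing a segment.** Define
$$D_i=\{q\in Q:\ q\cdot\lambda(v_i)\cdots\lambda(v_{n-1})\notin P_{k-c_m}(v_n)\}.$$
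Each $D_i$ is nonempty and downward closed, and $q\in D_i$ iff $q\cdot\lambda(v_i)\in D_{i+1}$.

Let $r_i$ be the largest $\ell\le k$ with $D_i\cap P_\ell(v_i)\neq\emptyset$. Then $r_0=k$ and $r_n<k-c_m$. By (P2), $r_{i+1}\ge r_i-1$. After deleting an initial segment of the walk, we may assume that $r_i<k$ for all $i>0$.

Consider the $B$ values
$$\ell=k-(c+3),\quad k-2(c+3),\quad\dots,\quad k-B(c+3).$$
For each of them, let $i(\ell)$ be the first index $i$ with $r_i\le\ell$. Then $i(\ell)>0$ and $r_{i(\ell)}=\ell$.

There are at most $4^{|Q|}$ possible pairs $\big(P_{\ell-c}(v_{i(\ell)}),\,D_{i(\ell)}\big)$. So two of the values, say $\ell>j$, give the same pair. With $a=i(\ell)<b=i(j)$, we have
$$P:=P_{\ell-c}(v_a)=P_{j-c}(v_b),\qquad D:=D_a=D_b,\qquad \ell-c\ge j+3,\qquad j\geq 0.$$

For $a\le i\le b$ we have $j\le r_i<k$. So $P_j(v_i)$ contains an element of $D_i$, while its subset $P_k(v_i)$ does not. Hence
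$$|P_j(v_i)|\ge m+1\qquad(a\le i\le b). \tag{1}$$

**Closing the segment into a circuit.** The vertices of $G$ are the $j$-types of $v_{a+1},\dots,v_{b-1}$, together with a new vertex $g$ labelled $\lambda(v_a)$. The edges are those of $T_j$, under the following convention. As the source of an edge, $g$ stands for the $j$-type of $v_a$. As the target of an edge, it stands for the $j$-type of $v_b$.

The walk $v_a\dots v_b$ gives a closed walk $e$ at $g$ that visits all of $G$. This circuit has three properties.

*(i) $P\cdot y\subseteq P$ for every loop $y$.*

It suffices to treat a nonempty loop that meets $g$ only at its ends. Such a loop is a walk in $T_j$ from the type of $v_a$ to the type of $v_b$. Realize it in a graph by Lemma 1(b). By (1), $(H_{m+1})$ applies to it at depth $j$. So
$$P\cdot y\subseteq P_j(v_a)\cdot y\subseteq P_{j-c}(v_b)=P.$$

*(ii) For every $p\in P$ there is a loop $y$ with $p\cdot y\notin D$.*

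We have $p\in P_{j+3}(v_a)$. Apply (P3) to $v_a\dots v_b$ at depth $j+1$. The resulting walk gives a loop $y$ of $G$ with $p\cdot y\in P_{j+1}(v_b)$. This set is disjoint from $D$, because $r_b=j<k$.

*(iii) $q\in D$ iff $q\cdot e\in D$.*

This holds because $D_a=D_b$.

**The contradiction.** Replace $e$ by a power with $h(e)$ idempotent. Properties (i)–(iii) still hold. Let $z$ be a reset loop.

Since $r_a=\ell$, there is some $q\in D\cap P_\ell(v_a)\subseteq D\cap P$. By (i), $q\cdot z\in P$. By (ii) and (iii), some loop $y$ satisfies $q\cdot zye\notin D$.

But $q\cdot e\in D$ by (iii), and $q\cdot zye\subseteq q\cdot e$ by (R1). This contradicts the downward closure of $D$. ∎

**Proposition 5.** *$\mathsf AL$ is defined by a CTL formula of depth at most $K=c_0+|Q|(c_0+1)$.*

*Proof.* We show that $v\models\mathsf AL$ iff $L\in P_K(v)$. The latter condition depends only on the $K$-type of $v$, so this proves the proposition. The forward implication is trivial.

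Suppose that $L\in P_K(v)$ and $v\not\models\mathsf AL$. Then there are a walk $u$ from $v$ to some vertex $s$, and a nonempty closed walk $e$ at $s$, with $ue^\omega\notin L$. We may assume that $h(e)$ is idempotent. Put $q=L\cdot u$. By Lemma 4, $q\in P_{|Q|(c_0+1)}(s)$.

The $|Q|+1$ sets $P_{i(c_0+1)}(s)$, for $0\le i\le|Q|$, form a decreasing chain and all contain $q$. So two consecutive ones are equal. That is, for some $j\ge c_0$,
$$q\in P_{j+1}(s)=P_j(s)=P_{j-c_0}(s).$$

Let $G$ be the subgraph of $T_j$ induced by the types on $e$, and let $g$ be the type of $s$. With the image of $e$, this is a circuit. Let $z$ be a reset loop. By Lemma 1(b) and Lemma 4,
$$q\cdot z\in P_{j-c_0}(s)=P_{j+1}(s).$$
So some vertex $s'\equiv_{j+1}s$ satisfies $\mathsf A(q\cdot z)$.

Let $\gamma$ define the union of the $j$-types in $G$. Then $s\models\mathsf{EG}\gamma$, and hence $s'\models\mathsf{EG}\gamma$. The types along a witnessing walk from $s'$ form an infinite walk in $G$ from $g$, and its label lies in $q\cdot z$. By (R2), $e^\omega\in q$. This contradicts $ue^\omega\notin L$. ∎

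Proposition 2, Lemma 3 and Proposition 5 together prove **Theorem B**.

## 6. The EXPSPACE algorithm

Theorem B quantifies over graphs of unbounded size, but one fixed graph is enough. Let $\mathcal C$ have a vertex $(a,S)$, labelled $a$, for each $a\in\Sigma$ and $S\subseteq\mathrm{Val}$. It has an edge $(a,S)\to(a',S')$ iff $a\cdot S'\subseteq S$.

**Lemma 6.** *(F) or (I) fails iff there are a vertex $\gamma=(a,S)$ of $\mathcal C$, nonempty closed walks $e,z$ at $\gamma$, and words $u,x$ such that:*

1. *$h(e)$ is idempotent, and every vertex of $z$ lies on $e$;*
2. *$(u\cdot t)(\varphi)=1$ for all $t\in S$;*
3. *either $\mathrm{tp}(zex)\in S$ and $uex\notin L$, or $\mathrm{tp}(z^\omega)\in S$ and $ue^\omega\notin L$.*

*Proof.* Given such data, let $G$ be the subgraph of $\mathcal C$ induced by the vertices of $e$. Every loop $w$ at $\gamma$ satisfies $w\cdot S\subseteq S$. So conditions 2 and 3 give a violation of (F) or (I).

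Conversely, take a violation in a circuit $(G,g,e)$ with $h(e)$ idempotent. Let $\zeta$ be $zex$ or $z^\omega$, according to the case. For each vertex $v$ of $G$, put
$$S_v=\{\mathrm{tp}(w\zeta): w\text{ is a walk from }v\text{ to }g\}.$$
The map $v\mapsto(\lambda(v),S_v)$ preserves labels and edges. The images of $g$, $e$ and $z$ satisfy conditions 1–3. ∎

We may take $AP$ to be the set of propositions occurring in $\varphi$. The following nondeterministic procedure searches for the data of Lemma 6.

1. Guess $\gamma$ and an idempotent $\mu$.
2. Guess $u$ letter by letter, storing only $h(u)$.
3. Guess $\mathrm{tp}(x)$, and check that it is realizable by an LTL satisfiability test [12].
4. Guess $z$ vertex by vertex, storing only the current vertex and the image under $h$ of the part guessed so far. For each vertex of $z$, guess in the same way a nonempty closed walk at $\gamma$ that passes through it and has image $\mu$.
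5. Check conditions 2 and 3 with $h(e)=\mu$.

Since $\mu$ is idempotent, the concatenation $e$ of the auxiliary walks in step 4 has image $\mu$, and it covers $z$. Conversely, if $e$ is given, it can serve as every auxiliary walk. By (M2), step 5 needs only the stored data. So the procedure is correct.

It uses space $2^{O(|\varphi|)}$. By Savitch's theorem, CTL-definability is in EXPSPACE.

If the answer is positive, an equivalent CTL formula can be found by enumeration, because equivalence of CTL\* formulas is decidable [7].

## 7. EXPSPACE-hardness

We reduce from exponential corridor tiling, which is EXPSPACE-complete [13]. The input consists of a set $\Theta$ of tiles, relations $H,V\subseteq\Theta^2$, tiles $\theta_0,\theta_1$, and a number $n\ge1$ in unary. The question is whether there is an array of tiles with $2^n$ columns and finitely many rows that begins with $\theta_0$, ends with $\theta_1$, and respects $H$ horizontally and $V$ vertically. We use the standard encoding by binary addresses, as in [15, 16].

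### The language

Let $\Delta_0=\Theta\cup\{0,1\}$ and $\Delta=\Delta_0\cup\{\diamond\}$. We work over the alphabet $\Delta\cup\{\#,!\}$, encoded so that every valuation of the propositions denotes a letter.

A *cell* $\langle i,\theta\rangle$ is the $n$-bit representation of $i$ followed by the tile $\theta$. An array is coded row by row. Each row is its sequence of cells, followed by $\diamond$. A *candidate* is the code of an array that meets all requirements except possibly $V$.

A word over $\Delta$ is a candidate iff it satisfies these local conditions:

- it begins with $\langle0,\theta_0\rangle$ and ends with $\theta_1\diamond$;
- each cell $\langle i,\theta\rangle$ with $i<2^n-1$ is followed by a cell $\langle i+1,\theta'\rangle$ with $(\theta,\theta')\in H$;
- each cell with address $2^n-1$ is followed by $\diamond$;
- each $\diamond$ that does not end the word is followed by a cell with address $0$.

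Let $\mathit{Bad}$ be the set of words over $\Delta$ of length at least $2$ that are not candidates. By locality, it is a finite union of sets of the forms $\{w\}$, $w\Delta^*$, $\Delta^*w$ and $\Delta^*w\Delta^*$.

Let $\mathit{Err}$ be the union of the sets
$$\langle i,\theta\rangle\,\Delta_0^*\diamond\Delta_0^*\,\langle i,\theta'\rangle\qquad\text{for } 0\le i<2^n,\ (\theta,\theta')\notin V.$$
A candidate codes a solution iff it has no factor in $\mathit{Err}$.

Let $L$ be the safety language of infinite words that have no factor in either of the sets
$$\text{(B1)}\quad \mathit{Err}\,\#,\qquad\qquad\text{(B2)}\quad \#\,\mathit{Bad}\,\#\,(\#\cup\Delta\#)^*\,!\ .$$
A *block* is a maximal factor over $\Delta$.

### A polynomial-size LTL formula for $L$

The local conditions give a polynomial-size formula $\mathit{cand}$ saying that the block starting here is a candidate. A (B2) factor starts exactly where the following formula holds:
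$$\#\wedge\mathsf X\Big(\Delta\wedge\mathsf X\Delta\wedge\neg\mathit{cand}\wedge\Delta\,\mathsf U\big(\#\wedge((\#\vee(\Delta\wedge\mathsf X\#))\,\mathsf U\,!)\big)\Big).$$

Let $\mathit{cell}_\theta$ say that a cell with tile $\theta$ starts here, and put $\mathit{last}_\theta=\mathit{cell}_\theta\wedge\mathsf X^{n+1}\#$. A block has at most one position satisfying $\mathit{last}_\theta$. So a (B1) factor starts exactly where, for some $(\theta,\theta')\notin V$,
$$\mathit{cell}_\theta\ \wedge\ \Delta_0\mathsf U\big(\diamond\wedge\mathsf X(\Delta_0\mathsf U\,\mathit{last}_{\theta'})\big)\ \wedge\ \bigwedge_{i<n}\Big(\mathsf X^i1\leftrightarrow\Delta\,\mathsf U(\mathit{last}_{\theta'}\wedge\mathsf X^i1)\Big).$$

### If a solution exists, $\mathsf AL$ is not CTL-definable

Let $W=W_1\cdots W_m$ be the code of a solution. Let $G$ have a vertex $g$ labelled $\#$ and vertices $1,\dots,m$ labelled $W_1,\dots,W_m$. Its edges are $g\to i$ and $i\to g$ for all $i$, and $i\to i+1$ for $i<m$. Put
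$$e=\#W_1\#W_2\cdots\#W_m,\qquad z=\#W,\qquad u=\#00,\qquad x=\#\,!^\omega .$$

In a word of $u\Lambda ze^rx$, each block is $00$ or a factor of $W$. So the word has no (B1) factor. Its last block of length at least $2$ is the candidate $W$, so it has no (B2) factor. Thus $u\Lambda ze^rx\subseteq L$ for all $r$.

However, $ue^rx$ begins with a (B2) factor. So (F) fails.

### If no solution exists, $\mathsf AL$ is CTL-definable

Let $Y$ be a finite union of products of letters and starred subalphabets, and let $\alpha$ be a CTL formula. Write $\langle Y\rangle\alpha$ for "some walk from here with label in $Y$ ends at a vertex satisfying $\alpha$". This is expressible in CTL: use $a\wedge\mathsf{EX}(\cdot)$ for a letter $a$, and $\mathsf E(\Gamma\,\mathsf U\,\cdot)$ for a factor $\Gamma^*$.

Put $\sigma=\#\vee(\Delta\wedge\mathsf{EX}\#)$ and
$$\chi=\mathsf{EF}\langle\mathit{Err}\rangle\#\ \ \vee\ \ \mathsf{EF}\langle\#\mathit{Bad}\rangle\Big(\#\wedge\mathsf E\big(\sigma\,\mathsf U\,(\#\wedge\mathsf{EX}\,!)\big)\Big).$$

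If some walk has a forbidden factor, then $\chi$ holds. Conversely, the first disjunct gives a (B1) factor.

Suppose that only the second disjunct holds. Then some walk has a factor $\#w\#y\,!$ with the following properties: $w\in\mathit{Bad}$, $y\in(\Delta\cup\{\#\})^*$, the word $\#y$ ends in $\#$, and each $\Delta$-vertex in $y$ has a $\#$-successor.

No block in $y$ is a candidate. Indeed, since there is no solution, a candidate has a factor in $\mathit{Err}$. The last letter of this factor would lie at a vertex with a $\#$-successor, so the first disjunct would hold.

Hence the last block of length at least $2$ in $\#w\#y$ belongs to $\mathit{Bad}$, and it yields a (B2) factor. Therefore $\mathsf AL\equiv\neg\chi$.

Since EXPSPACE is closed under complement, this completes the proof of **Theorem A**. ∎

## 8. Consequences

**Corollary 7.** *The following problems are decidable.*

1. *Given a CTL\* formula, is it expressible in both LTL and CTL?*
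2. *Given an $\omega$-regular language $L$, is $\mathsf AL$ expressible in CTL?*

*Proof.* For the first problem, use [4] to test expressibility in LTL and to obtain an LTL formula. Then apply Theorem A.

For the second, suppose a CTL formula defines $\mathsf AL$. Deleting its path quantifiers gives an LTL formula that agrees with $L$ on ultimately periodic words, and hence everywhere. So $L$ must be LTL-definable. This is decidable, and a formula can be computed [5, 14]. Then apply Theorem A. ∎

The universal path quantifier does not distribute over disjunction. Nevertheless, we have the following closure property.

**Corollary 8.** *Let $\varphi,\psi$ be LTL formulas. If $\mathsf A\varphi$ and $\mathsf A\psi$ are expressible in CTL, then so is $\mathsf A(\varphi\vee\psi)$.*

*Proof.* Use the morphism $h$ of $\varphi\vee\psi$. The proof of Lemma 3 works unchanged when $Q$ consists of the residuals of both languages. It gives one loop that satisfies (R1) and (R2) for all of them. Both properties pass from $q_1$ and $q_2$ to $q_1\cup q_2$. So the union has reset loops, and Proposition 5 applies. ∎

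Finally, consider ECTL⁺, the extension of CTL by fairness and Boolean combinations of path formulas [6, 16]. It is as expressive as CTL extended by the operators $\mathsf E(\mathsf G\alpha\wedge\mathsf{GF}\beta_1\wedge\dots\wedge\mathsf{GF}\beta_r)$ [11].

**Theorem C.** *Let $L$ be LTL-definable. Then $\mathsf AL$ is ECTL⁺-definable iff (F) holds and (I) holds for all loops $z$ that visit every vertex. This is decidable.*

*Proof.* Define types using the additional operators. There are still finitely many types of each depth. Lemma 1 still holds, because each new formula $\xi$ satisfies $\xi\equiv\alpha\wedge\mathsf{EX}\xi$.

*Necessity.* Only the new operators need checking in the claim of Proposition 2. A walk that leaves the high layers is matched by one with a common suffix. An infinite high walk occurs only in Case I. As $z$ now visits all of $G$, both this walk and its match visit the $j$-type of every high vertex infinitely often.

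*Sufficiency.* Steps 1 and 2 of Lemma 3 use only (F), and Lemma 4 uses only (R1). So these remain valid.

In Proposition 5, replace $\mathsf{EG}\gamma$ by the formula that also requires each type in $G$ to occur infinitely often. We find that $q\cdot z$ contains the label of a walk from $g$ that visits every vertex infinitely often. We may take it to be $yf^\omega$, where $y$ and $f$ are loops, $f$ visits every vertex, and $h(f)$ is idempotent.

Let $w$ be any loop. Apply (F′) to the circuit $(G,g,f)$, the residual $q\cdot zw$ and the loop $zy$. By Step 1, this gives $q\cdot zyf\subseteq q\cdot zwf$. Hence $\Lambda f^\omega\subseteq q\cdot z$. The restricted form of (I) gives $e^\omega\in q\cdot z$. Then $e^\omega\in q$ by (R1), which is the required contradiction.

*Decidability.* Lemma 6 still holds if, in the second alternative of condition 3, we require $e$ and $z$ to have the same vertex set. For each $\gamma$ and each vertex set of the finite graph $\mathcal C$, one can compute the images under $h$ of the closed walks at $\gamma$ with exactly that vertex set. So the conditions can be checked. ∎

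The results here concern properties of the form $\mathsf AL$. We do not settle whether CTL-definability is decidable for arbitrary CTL\* formulas.
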